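\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\mc}{\mathcal}
\newcommand{\les}{\lesssim}
\newcommand{\dd}{\,d}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ai}{Ai}

\title[Generic Soliton Resolution]{Soliton Resolution for Korteweg--de Vries Equations with a Generic Nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the generalized Korteweg--de Vries equation on the line
$$
\partial_t u+\partial_x(\partial_x^2u+f(u))=0.
$$
We prove soliton resolution, outside a set of times of density zero, for a residual set of nonlinearities $f$. Every solution bounded in $H^1$ splits into widely separated solitons and a remainder that tends to zero uniformly. No smallness, symmetry, spatial decay or spectral condition is assumed.

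For generic $f$ near the quartic nonlinearity, the speeds converge and the remainder tends to zero in the energy norm in the soliton region. If the limiting speeds are distinct, there are no exceptional times.

The proof has two new ingredients. For generic $f$, a crest whose height changes must emit high frequency radiation. For a solution whose crests keep their height, an identity along level curves forces the profile to travel rigidly.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main result}
Consider the equation
\begin{equation}\label{gkdv}
\partial_t u+\partial_x(\partial_x^2u+f(u))=0,\qquad u(t,x)\in\R,\quad x\in\R,
\end{equation}
where $f\in C^1(\R)$ and $f(0)=f'(0)=0$. A \emph{soliton} of speed $c$ is a nonzero $Q\in H^1(\R)$ such that
\begin{equation}\label{sol}
Q''+f(Q)=cQ.
\end{equation}
It gives the solution $Q(x-ct)$. A soliton is even after a translation, and we normalize it so.

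An \emph{$R$-bounded solution} on an interval $I$ is a distributional solution of \eqref{gkdv}, weakly continuous in $H^1$, with $\|u(t)\|_{H^1}\le R$ for $t\in I$. For $1\le k\le\infty$ let
$$
\mc F^k=\{f\in C^k(\R)\mid f^{(j)}(0)=0\text{ for all }j\le k\},
$$
and let $X^k$ consist of the $g\in\mc F^k$ for which every $g^{(j)}$, $j\le k$, is bounded. With the norms $\|g^{(j)}\|_\infty$, it is a complete metric space. The power $u^p$ belongs to $\mc F^{p-1}$.

\begin{theorem}[Main result]\label{main}
Let $1\le k\le\infty$ and $f_0\in\mc F^k$. There exists a dense $G_\delta$ subset $\mc G$ of $f_0+X^k$ such that, for $f\in\mc G$, equation \eqref{gkdv} has the following properties:
\begin{enumerate}
\item[1.] For all $R,\epsilon>0$ there exists $T$ such that, if $u$ is an $R$-bounded solution on an interval $I$ with $T\le|I|<\infty$, then for all $t\in I$ outside a set of measure at most $\epsilon|I|$ there are $N\ge0$, solitons $Q_j$ and points $x_j$ with
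\begin{equation}\label{res}
\begin{gathered}
\Big\|u(t)-\sum_{j=1}^NQ_j(\cdot-x_j)\Big\|_{L^\infty(\R)}\le\epsilon,\\
\min_{i\ne j}|x_i-x_j|\ge1/\epsilon,\qquad \sum_{j=1}^N\|Q_j\|_{H^1}^2\le R^2.
\end{gathered}
\end{equation}
\item[2.] If $u$ is an $R$-bounded solution on $[0,\infty)$, then \eqref{res} holds with $\epsilon=\epsilon(t)\to0$ as $t\to\infty$ in a set of density one.
\item[3.] There are no breathers: a nonzero $R$-bounded solution with $u(t+T,x)\equiv u(t,x-y)$ for some $T>0$ and $y\in\R$ is a travelling soliton.
\end{enumerate}
\end{theorem}

The solitons in \eqref{res} may depend on $t$. When solitons are stable, we obtain fixed speeds and convergence in the energy norm. We state this near the quartic equation, which is the standard nonintegrable model. Strong solutions are defined in Section \ref{setting}; each $H^1$ initial value generates one.

\begin{theorem}[Resolution in the energy norm]\label{strong}
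Let $f_0(u)=u^4$, $k=3$, and $\beta>0$. If $f\in\mc G$ and $\|f-f_0\|_{X^3}$ is small enough, depending only on $\beta$, then the following holds.

For every strong solution $u$ on $[0,\infty)$ there are $N\ge0$, speeds $c_1\ge\ldots\ge c_N\ge\beta$, and functions $x_j(t)$ such that
\begin{equation}\label{resH1}
\Big\|u(t)-\sum_{j=1}^NQ_{c_j}(\cdot-x_j(t))\Big\|_{H^1(x>\beta t)}\to0,
\end{equation}
$x_j(t)/t\to c_j$, and $|x_i(t)-x_j(t)|\to\infty$ for $i\ne j$, as $t\to\infty$ in a set of density one. Here $Q_c$ is the unique soliton of speed $c$. If the $c_j$ are pairwise distinct, these limits hold as $t\to\infty$ without restriction.
\end{theorem}

Some condition on $f$ is necessary: $u^3\in\mc F^2$, and the modified KdV equation has breathers. Our results fall short of the full conjecture in three respects. They do not decide whether a given function, such as $u^4$ itself, belongs to $\mc G$. They allow exceptional times, except in the last statement of Theorem \ref{strong}. They do not identify the remainder with a free wave.

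\subsection{Background and history of the problem}
The soliton resolution conjecture asserts that a bounded solution of a dispersive equation eventually consists of solitons and decaying radiation. It originates in the experiments of Zabusky--Kruskal \cite{zk}. For integrable equations it is accessible by inverse scattering: see Eckhaus--Schuur \cite{es} for KdV and Chen--Liu \cite{cl} for the modified equation, where breathers must be included.

For energy-critical wave equations, Duyckaerts--Kenig--Merle \cite{dkm} and Jendrej--Lawrie \cite{jl} proved resolution in the radial case. Duyckaerts--Jia--Kenig--Merle \cite{djkm} proved it without symmetry along a sequence of times. These proofs use finite speed of propagation. Burq--Raugel--Schlag \cite{brs} and C\^ote--Martel--Yuan \cite{cmy} treated damped Klein--Gordon equations, whose energy is a Lyapunov function.

For Schr\"odinger equations in high dimensions, Tao \cite{tao} constructed a compact attractor. This leaves the \emph{rigidity problem}: to show that a large solution which does not radiate is a soliton. Komech--Komech \cite{kk} solved it for a Klein--Gordon field with a nonlinearity concentrated at one point. The conjecture that global attraction to solitons holds for generic equations is formulated in Komech--Kopylova \cite{kko}.

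For \eqref{gkdv}, Martel--Merle \cite{mm1}, \cite{mm2} proved rigidity near a soliton and deduced asymptotic stability. Martel--Merle--Tsai \cite{mmt} extended this to ordered sums of solitons. Mu\~noz--Ponce \cite{mp} excluded breathers in several situations by virial identities. To our knowledge, resolution into solitons for arbitrary large data was not known for any nonintegrable equation \eqref{gkdv} that has solitons, even along a sequence of times.

The idea that oscillating localized states are destroyed by radiation is familiar from the perturbative work of Segur--Kruskal \cite{sk}, Denzler \cite{den}, and Soffer--Weinstein \cite{sw}. Here we apply it to solutions about which nothing is known in advance.

\subsection{Centre-stable manifolds}
Our starting point is the work of Beceanu \cite{bec}, which followed that of Schlag \cite{schlag}. For the cubic Schr\"odinger equation in $\R^3$, it shows that solutions which stay near the ground states form a centre-stable manifold and split into a soliton and radiation. It also raises the question of the global object behind this local manifold. Nakanishi--Schlag \cite{ns} described the radial dynamics slightly above the ground state energy. This theory relies on spectral information about the linearized operator; see Kim \cite{kim} for recent progress.

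Soliton resolution predicts the global answer: the bounded solutions which do not disperse are those attracted by sums of solitons. Theorem \ref{main} proves a statement of this kind at all energies and with no spectral input. It covers generic perturbations of the $L^2$-supercritical powers $u^p$, $p\ge6$, whose solitons are unstable and have centre-stable manifolds, by Jin--Lin--Zeng \cite{jlz}.

We do not prove resolution for the Schr\"odinger equation itself. Section \ref{humps} uses the fact that $u_x$ vanishes at a crest. For a complex field, the gradient of the phase survives at a crest of $|u|$.

\subsection{Setting and notations}\label{setting}
Let $F(u)=\int_0^uf$ and
$$
\begin{aligned}
\rho&=\tfrac12u^2,& j_0&=\tfrac32u_x^2-uf(u)+F(u),\\
e&=\tfrac12u_x^2-F(u),& j_1&=\tfrac12(u_{xx}+f(u))^2+u_{xx}^2-f'(u)u_x^2.
\end{aligned}
$$
Mass and energy are $M=\int\rho\dd x$ and $E=\int e\dd x$. For a $C^3$ weight $\chi(t,x)$ that is constant near $x=+\infty$ and near $x=-\infty$, the local conservation laws are
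\begin{align}
\frac d{dt}\int\chi\rho\dd x&=\int(\chi_t\rho-\chi_xj_0+\chi_{xxx}\rho)\dd x,\label{mass}\\
\frac d{dt}\int\chi e\dd x&=\int(\chi_te-\chi_xj_1+\tfrac12\chi_{xxx}u_x^2)\dd x.\label{energy}
\end{align}
Every $R$-bounded solution satisfies \eqref{mass}, by mollification in $x$.

A \emph{strong solution} is a solution in $C_tH^1_x$ that has $u_{xx}\in L^2_{\loc}$ and satisfies \eqref{energy}. For $f\in C^3$, the contraction argument of Kenig--Ponce--Vega \cite{kpv} gives a local strong solution for all $H^1$ data. For $f\in u^4+X^3$ it is global and bounded in $H^1$, by conservation of $M$ and $E$. Our proofs do not use existence or uniqueness.

From \eqref{sol} and its first integral $(Q')^2=cQ^2-2F(Q)$, a soliton of speed $c$ satisfies
\begin{equation}\label{solid}
E+cM=\int(Q')^2>0,\qquad\int j_0=-cM,\qquad\int j_1=-cE.
\end{equation}

We write $S_{t,x}U=U(t+\cdot,x+\cdot)$ for translations and $\langle g\rangle_T=\frac1T\int_0^Tg\dd t$ for time averages. The gradient $\nabla$ is taken in $(t,x)$.

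\subsection{Proof outline}
Time averages of a bounded solution are described by translation invariant measures on the space of eternal solutions. We show that, for generic $f$, these measures live on travelling waves. The failure of this property is a countable union of closed conditions on $f$. Hence it suffices to study a dense class of nonlinearities, and we take those that vanish on some interval $[-\delta,\delta]$.

For such $f$, almost every eternal solution is nonradiative, by Poincar\'e recurrence. If $f$ has a weak singularity at a level $h$, a crest that crosses this level emits radiation that nothing can cancel. A first category argument then shows that, for generic smooth $f$, regular level curves above $\delta$ are neither created nor destroyed (Proposition \ref{graphs}).

Next we integrate conservation laws along these curves. Each hump has a single crest, and the mean of $u_x^2$ on each level is that of a soliton (Lemma \ref{hump}). The variance of $u_x^2$ can only increase as the level decreases, yet it is small at low levels (Lemma \ref{variance}). So humps move rigidly in the limit $\delta\to0$, and a second category argument proves Theorem \ref{main}.

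Theorem \ref{strong} follows from Theorem \ref{main} and a propagation estimate in the variable $x/t$, of the kind used in many-body scattering. It is related to the comparison of mass and energy currents in Tao \cite{tao2}, and it is combined with the monotonicity argument of \cite{mm1}, \cite{mmt}.

\subsection{Linear results}
Suppose that $f=0$ on $[-\delta,\delta]$. The Airy equation has the solutions
\begin{equation}\label{airy}
\psi(t,x)=\int e^{i(\xi x+\xi^3t)}a(\xi)\dd\xi.
\end{equation}

\begin{definition}
For $A\ge1$, let $\mc N(f,A)$ be the set of $A$-bounded solutions $U$ on $\R$ such that $|U|\le\delta$ for $|x|\ge A(1+|t|)$ and
$$
\lim_{t\to\pm\infty}\int U\psi\dd x=0\quad\text{for all $\psi$ as in \eqref{airy} with }a\in C_c^\infty(\{|\xi|>A\}).
$$
Elements of $\mc N(f)=\bigcup_A\mc N(f,A)$ are called \emph{nonradiative}.
\end{definition}

The set $\mc N(f)$ is translation invariant. The waves $\psi$ in the definition decay rapidly on the cone $|x|\le A(1+|t|)$, which contains the support of $f(U)$. So the two limits always exist, and they vanish if and only if
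\begin{equation}\label{duh}
\int U(t)\psi(t)\dd x=\int_{-\infty}^t\!\int f(U)\psi_x\dd x\dd t'=-\int_t^\infty\!\!\int f(U)\psi_x\dd x\dd t'.
\end{equation}
This form of the condition is preserved by locally uniform limits of $f$ and $U$.

Linear estimates for the Airy equation give the following result, proved in Section \ref{linear}.

\begin{theorem}\label{lin}
Let $m\ge10$ be an integer and let $f\in C^{m-1,1}_{\loc}$ vanish on $[-\delta,\delta]$.
\begin{enumerate}
\item[1.] The set $\mc N(f,A)$ is bounded in $C^{m-1}_{\loc}(\R^2)$, with bounds that depend only on $m$, $A$ and $\|f\|_{C^{m-1,1}([-A,A])}$.
\item[2.] Suppose that $f(u)-\epsilon(u-h)_+^m$ is smooth for some $\epsilon\ne0$ and $|h|>\delta$. Let $U\in\mc N(f)$. If $\nabla U$ has no zero on $\{t=0,\ U=h\}$, then $U_x$ has no zero on this set.
\end{enumerate}
\end{theorem}

The first part is akin to the smoothness theorem of Laurent--Martel \cite{lm}. The second is in the spirit of the principle that corners scatter \cite{bps}.

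\section{The Nonlinear Result}
\subsection{Invariant measures}\label{measures}
Fix $R\ge1$ and $\Lambda$, and consider nonlinearities with $|f'|\le\Lambda$ on $[-R,R]$. Every $R$-bounded solution on $\R$ belongs to
$$
\mc K=\big\{U\in C(\R^2)\mid\|U(t)\|_{H^1}\le R,\ \|U(t)-U(t')\|_{H^{-2}}\le R(1+\Lambda)|t-t'|\big\}.
$$
By interpolation, $\mc K$ is bounded and uniformly equicontinuous. It is therefore compact for locally uniform convergence. Fix a metric $d\le1$ for this topology on $C(\R^2)$.

Let $\mc T\subset C(\R^2)$ be the closed set of functions that are constant along some direction. A nonzero $R$-bounded solution in $\mc T$ is a travelling soliton. For integers $n\ge1$ set
$$
\Theta_n(U)=\big(|U(0,0)|-\tfrac1n\big)_+\,d(U,\mc T),\qquad\overline\Theta_n(U)=\int_\R\Theta_n(S_{0,x}U)\dd x.
$$
Then $\Theta_n\in C_c(\mc K\setminus\{0\})$ and $\Theta_n(U)\le nU(0,0)^2\,d(U,\mc T)$.

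\begin{definition}
$\mathfrak M(f,R)$ is the set of Borel measures $\mu$ on the nonzero $R$-b(ounded) solutions on $\R$ that are invariant under all $S_{t,x}$ and satisfy $\int U(0,0)^2\dd\mu\le R^2$.
\end{definition}

The bound $\int U(t,x)^2\dd\mu\le R^2$, valid at all $(t,x)$, controls the measure of each compact subset of $\mc K\setminus\{0\}$. Consequently:
\begin{equation}\label{cpt}
\parbox{0.85\textwidth}{if $f_j\to f$ in $C^1_{\loc}$ and $\mu_j\in\mathfrak M(f_j,R)$, then a subsequence of $\mu_j$ converges vaguely on $\mc K\setminus\{0\}$ to an element of $\mathfrak M(f,R)$.}
\end{equation}

\begin{lemma}\label{recur}
Let $\mu\in\mathfrak M(f,R)$ and $d\nu=U(0,0)^2\dd\mu$. For all $T>0$,
\begin{equation}\label{palm}
\int\Theta_n\dd\mu=\int\frac{\langle\overline\Theta_n(S_{t,0}U)\rangle_T}{\|U(0)\|_2^2}\dd\nu.
\end{equation}
If $f=0$ on $[-\delta,\delta]$, then $\nu$-almost every $U$ belongs to $\mc N(f)$.
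\end{lemma}
\begin{proof}
By Fubini's theorem and invariance in $x$, nonnegative Borel functions $\Phi_1,\Phi_2$ satisfy
$$
\int\Phi_1(U)\int_\R\Phi_2(S_{0,x}U)\dd x\dd\mu=\int\Phi_2(U)\int_\R\Phi_1(S_{0,x}U)\dd x\dd\mu.
$$
Let $\Phi\ge0$ be invariant under spatial translations, and take $\Phi_1=\Phi\,U(0,0)^2/\|U(0)\|_2^2$ and $\Phi_2=U(t,0)^2$. Mass is conserved, so
$$
\int\Phi\dd\nu=\int\Phi\,U(t,0)^2\dd\mu=\int\Phi\circ S_{-t,0}\dd\nu.
$$
Thus time translations preserve the finite measure $\nu$ on the $\sigma$-algebra of spatially invariant Borel sets. Taking instead $\Phi=1$ and $\Phi_2=\Theta_n$, and then averaging in time, gives \eqref{palm}.

Now let $f=0$ on $[-\delta,\delta]$. By \eqref{mass}, for $y>0$ and $L\ge1$,
$$
\int_{|x|>y+L}U(t)^2\dd x\le\int_{|x|>y}U(0)^2\dd x+C|t|/L.
$$
Choose $y$ large and $L$ a large multiple of $1+|t|$. Interpolating with the $H^1$ bound, we get $|U|\le\delta$ for $|x|\ge A(1+|t|)$, for some $A\ge R$.

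For $\epsilon,L>0$, let $B_{\epsilon,L}$ be the set of $U$ such that $U(0)$ has $L^2$ norm less than $\epsilon$ outside some interval of length $L$. These sets are spatially invariant, and their union over $L$ contains every $U$. By Poincar\'e recurrence, for almost every $U$ and every $\epsilon$ there are $L$ and arbitrarily large times $t$ of both signs with $S_{t,0}U\in B_{\epsilon,L}$. At these times
$$
\Big|\int U\psi\dd x\Big|\le\epsilon\|\psi(t)\|_2+R\sqrt L\,\|\psi(t)\|_\infty.
$$
Since $\|\psi(t)\|_\infty\to0$ and $\epsilon$ is arbitrary, the limits of $\int U\psi\dd x$ at $\pm\infty$ vanish.
\end{proof}

\subsection{The first category argument: level curves}
Let $\mc F_\delta$ be the Fr\'echet space of smooth functions that vanish on $[-\delta,\delta]$, with the $C^\infty_{\loc}$ topology. For $f\in\mc F_\delta$, nonradiative solutions are smooth by Theorem \ref{lin}. A level $h$ is \emph{regular} for $U$ if $\nabla U\ne0$ on $\{U=h\}\subset\R^2$. Almost every level is regular, by Sard's theorem.

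\begin{proposition}\label{graphs}
There is a dense set $\mc G_\delta\subset\mc F_\delta$ with the following property. If $f\in\mc G_\delta$, $U\in\mc N(f)$, and $h$ is a regular level with $|h|>\delta$, then $\{U=h\}$ is a finite disjoint union of smooth curves, each of which is the graph $x=X(t)$ of a continuous function on $\R$.
\end{proposition}
\begin{proof}
For integers $A,n\ge1$ and rational $h$ with $|h|>\delta$, let $Z(A,n,h)$ be the set of $f\in\mc F_\delta$ for which some $U\in\mc N(f,A)$ satisfies
\begin{equation}\label{tang}
\begin{gathered}
|\nabla U(0,x)|\ge1/n\quad\text{whenever }|U(0,x)-h|<1/n,\\
U(0,x_0)=h\text{ and }U_x(0,x_0)=0\quad\text{for some }x_0.
\end{gathered}
\end{equation}
Here necessarily $|x_0|\le A$, so \eqref{tang} is preserved by $C^1_{\loc}$ limits. By \eqref{duh} and the first part of Theorem \ref{lin}, $Z(A,n,h)$ is closed.

Suppose that it contains a neighborhood of some $f_*$. By the symmetry $u\mapsto-u$ we may assume $h>\delta$. If $m$ is large and then $\epsilon>0$ is small, the function $\tilde f=f_*+\epsilon(u-h)_+^m$ is a locally uniform limit of functions in this neighborhood which are bounded in $C^m_{\loc}$: just mollify the second term. Passing to the limit in the corresponding solutions, we obtain $U\in\mc N(\tilde f,A)$ that satisfies \eqref{tang}. This contradicts the second part of Theorem \ref{lin}.

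By Baire's theorem, the complement $\mc G_\delta$ of all the sets $Z(A,n,h)$ is dense. Take $f\in\mc G_\delta$, and $U,h$ as in the statement. The curve $\{U=h\}$ is smooth, and its projection to the $t$ axis is proper. Suppose that $U_x=0$ at a point of the curve. Then $U_t\ne0$ there.

If $U_{xx}\ne0$ at this point, the spatial critical point persists for nearby times, and its value has nonzero time derivative. It therefore takes rational values arbitrarily close to $h$. On bounded time intervals, $|\nabla U|$ is bounded below wherever $U$ is close to $h$. So a translate of $U$ satisfies \eqref{tang} at a rational level, which is excluded.

Hence $U_{xx}=0$, and \eqref{gkdv} gives $U_{xxx}=-U_t\ne0$. The tangency is cubic, so $t$ is still strictly monotone along the curve. The projection is thus a proper local homeomorphism to $\R$, that is, a finite covering.
\end{proof}

\subsection{Humps}\label{humps}
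Fix $f\in\mc G_\delta$, with $\delta$ small and $|f'|\le\Lambda$ on $[-R,R]$, and an $R$-bounded $U\in\mc N(f)$. In this subsection and the next, constants in $\les$ depend only on $R$ and $\Lambda$. Constants in $O(\cdot)$ may depend on $U$ and $\delta$, but not on $T\ge1$.

Identity \eqref{energy} holds for $U$. Indeed, on a bounded time interval one can split the weight into a compactly supported part and a part supported where $f(U)=0$. For the first we use the smoothness of $U$, and for the second we mollify the Airy equation.

Choose $\delta_0\in(\delta,2\delta)$ such that $\pm\delta_0$ are regular. A \emph{hump} is a component of $\{|U|>\delta_0\}\subset\R^2$. By Proposition \ref{graphs}, it is a strip $Y^-(t)<x<Y^+(t)$, $t\in\R$. Its width is at most $R^2/\delta^2$. We treat positive humps; negative ones are symmetric.

A regular level that is attained inside such a strip at one time is attained there at all times. Hence the maximum $h_0$ of $U(t)$ on the hump does not depend on $t$. Set
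$$
V=2F(h_0)/h_0^2,\qquad q(h)=\tfrac12Vh^2-F(h).
$$
Then $q(h_0)=0$, $|V|\le\Lambda$, and $|q(h)|\les h^2$. A soliton of speed $V$ would satisfy $\frac12(Q')^2=q(Q)$.

\begin{lemma}\label{hump}
We have $Y^\pm(T)=VT+O(\sqrt T)$. If $x=X(t)$ is a level curve in the hump, at a regular level $h$, then uniformly in $h$
\begin{equation}\label{mean}
\big\langle\tfrac12U_x(t,X(t))^2\big\rangle_T=q(h)+O(T^{-1/2}).
\end{equation}
For each $t$, the restriction of $U(t)$ to the hump is first nondecreasing and then nonincreasing.
\end{lemma}
\begin{proof}
We use the conservation law
$$
\partial_t\big(\tfrac12U^2-hU\big)+\partial_x\big((U-h)(U_{xx}+f(U))-\tfrac12U_x^2-F(U)\big)=0.
$$
Let $U\in\mc N(f,A)$ and $L=A(1+T)$. Multiply by $\phi(x/L)$, where $\phi\in C_c^\infty$ equals $1$ on $[-1,1]$, and apply Green's theorem on $\{0<t<T,\ x>X(t)\}$. The terms at $t=0$ and $t=T$ are $O(\sqrt L)$. The terms containing derivatives of $\phi$ are $O(T/L)$, after integration by parts. Thus
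$$
\int_0^T\tfrac12U_x(t,X(t))^2\dd t=\tfrac12h^2\big(X(T)-X(0)\big)-TF(h)+O(\sqrt T).
$$
Since the width is bounded, we may replace $X(T)-X(0)$ by $Y^+(T)$.

If a $C^2$ function $w$ on an interval takes the same value at both endpoints, then at these endpoints
\begin{equation}\label{osc}
|w'|^2\le2\|w''\|_\infty(\max w-\min w).
\end{equation}
Let $h\uparrow h_0$ through regular levels, with $T$ fixed. By \eqref{osc}, applied to the components of $\{U(t)>h\}$, the left side of our identity tends to zero. This gives $Y^+(T)=VT+O(\sqrt T)$, and \eqref{mean} follows. In particular $q\ge0$ on $[\delta_0,h_0]$.

Suppose that the last assertion fails at time $t_0$. Then there is a compact interval in the hump on which the minimum $h_1\in(\delta_0,h_0)$ of $U(t_0)$ is smaller than both endpoint values. For regular $h$ slightly above $h_1$, take the component of $\{U<h\}$ that contains a minimum point. It is a strip between two level curves. In it $h_1\le U<h$ at time $t_0$, hence at all times.

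Let $h\downarrow h_1$ in \eqref{mean}, use \eqref{osc}, and then let $T\to\infty$. We get $q(h_1)=0$. Since $q\ge0$ near $h_1$, it follows that $q(h)=O((h-h_1)^2)$.

On the other hand, let $X(t,h)$ be the rightmost curve of level $h$ in the hump. For each $t$, the area formula bounds $\int_{\delta_0}^{h_0}|U_x(t,X(t,h))|^{-1}\dd h$ by the width. Jensen's inequality, \eqref{mean}, and Fatou's lemma give
$$
\int_{\delta_0}^{h_0}(2q(h))^{-1/2}\dd h\le R^2/\delta^2.
$$
The integral diverges at $h_1$, which is a contradiction.
\end{proof}

For $\delta_0<h<h_0$, let $X^-(t,h)<X^+(t,h)$ be the endpoints of the interval of the hump on which $U(t)>h$. Define
$$
P=\tfrac12U_x^2-q(U),\qquad P^\pm(t,h)=P(t,X^\pm(t,h)).
$$
By \eqref{mean}, $P^\pm$ has mean zero in time. The next lemma controls its variance, measured by
$$
D(t)=\sum_\pm\int_{2\sqrt\delta}^{h_0}P^\pm(t,h)^2\dd h.
$$

\begin{lemma}\label{variance}
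If $h_0>2\sqrt\delta$, then $\limsup_{T\to\infty}\langle D\rangle_T\les|\log\delta|^{-2/3}$.
\end{lemma}
\begin{proof}
We treat the right flank, where $U_x\le0$. On the left flank both terms in \eqref{twoterms} below change sign, and the argument is the same. Put
$$
z=U_{xx}-q'(U),\qquad H=\tfrac12U_x^2+q(U)=e+V\rho,\qquad\mc D=\partial_t+V\partial_x.
$$
Then
\begin{equation}\label{basic}
\mc DU=-z_x,\qquad P_x=U_xz,\qquad\mc DH=\partial_x\big(\tfrac12z^2-U_xz_x\big).
\end{equation}
For a smooth function $\omega=\omega(U)$, these identities and $U_x^2-H=P$ give
\begin{equation}\label{key}
\begin{aligned}
\mc D(\omega H)={}&\partial_x\Big(\omega\big(\tfrac12z^2-U_xz_x\big)+\omega'Pz-\tfrac12\omega''P^2\Big)\\
&-\tfrac32\omega'U_xz^2+\tfrac12\omega'''U_xP^2.
\end{aligned}
\end{equation}

Take $\omega$ nondecreasing on $[\delta_0,h_0]$, constant near $\delta_0$, and with $\omega(h_0)=0$. For $x\ge Y^+(t)$ replace $\omega(U)$ by the constant $\omega(\delta_0)$. Integrate over $\{0<t<T,\ x>X^+(t,h)\}$, with $h$ regular, and let $h\uparrow h_0$.

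The terms on the level curve disappear in this limit. Indeed, $\omega(h)\to0$, $P^+\to0$ uniformly on $[0,T]$ by \eqref{osc}, and
$$
\int H\dd X^+=q(h)\big(X^+(T,h)-X^+(0,h)\big)-\tfrac12\int_0^TU_xU_t\dd t
$$
stays bounded. The terms at $t=0$ and $t=T$ are bounded independently of $T$. Changing variables from $x$ to $h=U$, we find
\begin{equation}\label{twoterms}
\Big\langle\int_{\delta_0}^{h_0}\big(\tfrac32\omega'z^2-\tfrac12\omega'''(P^+)^2\big)\dd h\Big\rangle_T\to0\qquad\text{as }T\to\infty.
\end{equation}

For each dyadic $a\in[2\delta,\sqrt\delta/2]$, choose $\phi_a\in C_c^\infty((a,2a))$ with $0\le\phi_a\les1/a$ and $\int\phi_a=1$. Choose also a smooth $\phi$ with $0\le\phi\le1/R$, equal to $0$ below $\sqrt\delta$ and to $1/R$ above $2\sqrt\delta$. We may take $\omega'''=\phi_a-\phi$, because then $\omega''\ge0$ and $\omega'\ge0$ up to the level $h_0\le R$. By \eqref{twoterms},
\begin{equation}\label{mono}
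\Big\langle\int_{2\sqrt\delta}^{h_0}(P^+)^2\dd h\Big\rangle_T\les\frac1a\Big\langle\int_{\Omega_a}|U_x|^5\dd x\Big\rangle_T+a^4+o(1),
\end{equation}
where $\Omega_a(t)$ is the part of the flank with $a<U<2a$.

By \eqref{mean}, $\langle\int_{\Omega_a}|U_x|^3\dd x\rangle_T\les a^3$ for large $T$. By H\"older's inequality, the first term on the right of \eqref{mono} is therefore $\les\langle\int_{\Omega_a}U_x^6\dd x\rangle_T^{2/3}$.

To bound this, apply \eqref{energy} with the weight $L\chi((x-Vt)/L)$, where $L=T^{3/4}$, $0\le\chi'\in C_c^\infty$, and $\chi'=1$ on $[-1,1]$. We obtain
$$
\Big\langle\int_{|x-Vt|<L}U_{xx}^2\dd x\Big\rangle_T\les1,\qquad\text{hence}\qquad\Big\langle\int_{|x-Vt|<L}U_x^6\dd x\Big\rangle_T\les1
$$
by the Gagliardo--Nirenberg inequality. For large $T$ this region contains the hump, by Lemma \ref{hump}. The sets $\Omega_a$ are disjoint, and their number is comparable to $|\log\delta|$. So for each large $T$, one of them has $\langle\int_{\Omega_a}U_x^6\dd x\rangle_T\les|\log\delta|^{-1}$. We use this $a$ in \eqref{mono}.
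\end{proof}

\subsection{Rigidity}
\begin{proposition}\label{rigid}
Let $\delta_j\to0$, let $f_j\in\mc G_{\delta_j}$ satisfy $|f_j'|\le\Lambda$ on $[-R,R]$, and let $\mu_j\in\mathfrak M(f_j,R)$. Then $\int\Theta_n\dd\mu_j\to0$ for each $n$.
\end{proposition}
\begin{proof}
Consider a hump, a function $\phi\in C_c^\infty((\delta_0,h_0))$, and $\Phi(h)=\int_0^h\phi$. By \eqref{basic},
$$
\mc D\Phi(U)=\partial_x\big(\phi'(U)P-\phi(U)z\big)-\phi''(U)U_xP.
$$
Integrating over either flank gives
\begin{equation}\label{hodo}
\frac d{dt}\int\phi(h)\big(X^\pm(t,h)-Vt\big)\dd h=\int\phi''(h)P^\pm(t,h)\dd h.
\end{equation}

We claim that for each $\eta>0$ there is $\gamma=\gamma(\eta,n,R,\Lambda)>0$ with the following property, in the setting of Section \ref{humps}. If $\delta<\gamma$, $|U(0,0)|\ge1/n$, and the hump containing $(0,0)$ satisfies $\int_{|t|<1/\gamma}D\dd t<\gamma$, then $d(U,\mc T)<\eta$.

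Otherwise there are counterexamples $U_i$ with $\gamma\to0$. We may assume that their humps are positive, that $U_i\to U$ in $\mc K$, and that the heights and speeds converge to some $h_0\ge1/n$ and $V$.

The functions $X_i^\pm(0,\cdot)$ are monotone. They are bounded on compact subsets of $(0,h_0)$, because $\{U_i(0)>h\}$ has measure at most $R^2/h^2$ and the hump has a single crest. So along a subsequence they converge almost everywhere, to some $X^\pm$. By \eqref{hodo} and monotonicity in $h$,
$$
X_i^\pm(t,h)\to X^\pm(h)+Vt\qquad\text{for all $t$ and almost all $h\in(0,h_0)$.}
$$
On the flanks, $|\partial_xU_i|^2\les|P_i^\pm|+h^2$, and $P_i^\pm\to0$ in $L^2_{\loc}(dt\,dh)$. So, by Fatou's lemma, for almost all $h<h'$ in $(0,h_0)$,
$$
|X^\pm(h)-X^\pm(h')|\ge\liminf_i\int_0^1\!\int_h^{h'}\frac{d\tilde h\dd t}{|\partial_xU_i(t,X_i^\pm(t,\tilde h))|}\gtrsim\log\frac{h'}h.
$$
Hence $X^\pm(h)\to\pm\infty$ as $h\to0$, and the humps exhaust the plane. It follows that $U$ is a function of $x-Vt$. This contradicts $d(U,\mc T)\ge\eta$ and proves the claim.

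For small $\delta$ there are at most $n^2R^2$ humps of height at least $1/n$, because $\int|\partial_x(U^2)|\dd x\le R^2$. Moreover $\overline\Theta_n\le nR^2$. The claim, Chebyshev's inequality, and Lemma \ref{variance} imply
$$
\limsup_{T\to\infty}\langle\overline\Theta_n(S_{t,0}U)\rangle_T\les n\eta+n^3\gamma^{-2}|\log\delta|^{-2/3}
$$
for every $R$-bounded $U\in\mc N(f)$. The left side vanishes unless $\|U(0)\|_2\ge1/(n^2R)$. By Lemma \ref{recur} and the reverse Fatou lemma,
$$
\limsup_j\int\Theta_n\dd\mu_j\les n^5\eta.
$$
Now let $\eta\to0$.
\end{proof}

\subsection{The second category argument: resolution}\label{second}
\begin{proof}[Proof of Theorem \ref{main}]
For integers $R,n\ge1$ set
$$
B(R,n)=\Big\{f\in f_0+X^k\ \Big|\ \int\Theta_n\dd\mu\ge1/n\text{ for some }\mu\in\mathfrak M(f,R)\Big\}.
$$
This set is closed, by \eqref{cpt}. We show that it has empty interior.

Let $f\in f_0+X^k$. Since $f\in\mc F^k$, we can approximate it in $C^k_{\loc}$ by cutting it off near $0$ and mollifying. Hence there are $\delta_j\to0$ and $f_j\in\mc G_{\delta_j}$ with $f_j\to f$ in $C^k_{\loc}$. Take $\phi\in C_c^\infty$ equal to $1$ on $[-R,R]$. The functions $f+\phi(f_j-f)$ converge to $f$ in $f_0+X^k$, and they have the same $R$-bounded solutions as $f_j$. By Proposition \ref{rigid}, they lie outside $B(R,n)$ for large $j$.

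Let $\mc G$ be the complement of all the sets $B(R,n)$. It is a dense $G_\delta$. Since $\Theta_n$ increases with $n$, for $f\in\mc G$ we have $\int\Theta_n\dd\mu=0$ for all $n$, $R$ and $\mu\in\mathfrak M(f,R)$.

Fix $f\in\mc G$. Extend each $R$-bounded solution $u$ to an element of $\mc K$, constant in $t$ on each side of its interval, and set
$$
\vartheta_u(t)=\sum_{n\ge1}2^{-n}\min\big(1,\overline\Theta_n(S_{t,0}u)\big).
$$
Suppose that $u_j$ solves \eqref{gkdv} on bounded intervals $I_j$ with $|I_j|\to\infty$. Following Krylov--Bogolyubov, define measures on $\mc K\setminus\{0\}$ by
$$
\int\Phi\dd\mu_j=\frac1{|I_j|}\int_{I_j}\int_\R\Phi(S_{t,x}u_j)\dd x\dd t.
$$
They satisfy $\int U(t,x)^2\dd\mu_j\le R^2$ at all $(t,x)$. Times within bounded distance of $\partial I_j$ contribute nothing in the limit. So every vague limit point is translation invariant and is carried by solutions on $\R$; it belongs to $\mathfrak M(f,R)$. Therefore
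\begin{equation}\label{avg}
\frac1{|I_j|}\int_{I_j}\vartheta_{u_j}\dd t\to0.
\end{equation}

Next, let $t_j\in I_j$ satisfy $\dist(t_j,\partial I_j)\to\infty$ and $\vartheta_{u_j}(t_j)\to0$. By uniform continuity, $\sup_x\Theta_n(S_{t_j,x}u_j)\to0$ for each $n$. So every nonzero weak limit of translates of $u_j(t_j)$ is a translate of a soliton.

Given $\eta>0$, extract such limits successively, at points where the remainder has size at least $\eta/2$. Along a subsequence this gives
\begin{equation}\label{prof}
\begin{gathered}
u_j(t_j)=\sum_{i=1}^NQ_i(\cdot-x_{i,j})+r_j,\qquad\limsup_j\|r_j\|_\infty<\eta,\\
r_j(\cdot+x_{i,j})\rightharpoonup0\text{ in }H^1,\qquad|x_{i,j}-x_{l,j}|\to\infty\text{ for }i\ne l.
\end{gathered}
\end{equation}
The extraction stops because $\sum_i\|Q_i\|_{H^1}^2\le R^2$ and $\|Q_i\|_{H^1}\ge\eta/2$.

If assertion 1 failed, \eqref{avg} would let us choose such times $t_j$ among those where \eqref{res} is false. This contradicts \eqref{prof} with $\eta=\epsilon$. Assertion 2 follows by applying assertion 1 on the intervals $[2^j,2^{j+1}]$. For assertion 3, $\vartheta_u$ is periodic with mean zero, so $u\in\mc T$.
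\end{proof}

\subsection{Convergence in the energy norm}
We now prove Theorem \ref{strong}. Let $v_0=\beta/2$, $\kappa=\beta/20$, and $f=u^4+g\in\mc G$, with $g$ small in $X^3$. Fix a strong solution $u$ and write $\vartheta=\vartheta_u$.

For $c\ge\kappa$, the first integral of \eqref{sol} shows that there is no negative soliton and at most one positive soliton $Q_c$. Rescaling to $c=1$ replaces $g$ by $c^{-4/3}g(c^{1/3}\,\cdot)$, which is small in $X^3$ uniformly in $c\ge\kappa$. For $g=0$ one has $M(Q_c)=c^{1/6}M(Q_1)$ and $E(Q_c)=-cM(Q_c)/7$. So the implicit function theorem, applied to even functions, gives a $C^3$ family $Q_c$, $c\ge\kappa$, with
$$
\frac d{dc}M(Q_c)>0,\qquad\sigma(c):=-\frac{E(Q_c)}{M(Q_c)}\ge\frac c8.
$$
Since $dE/dc=-c\,dM/dc$, \eqref{solid} gives $\sigma'>0$. Note that $\sigma(v_0)>\kappa$.

First we dispose of large values of $x/t$. Choose $K$ so that $e+K\rho\ge\frac12(u_x^2+u^2)$. Then choose $B>\beta+2$ so that $j_1+Kj_0+v(e+K\rho)\ge0$ for $v\ge B-2$. Apply \eqref{mass} and \eqref{energy} with the weight $\phi(x/(t+t_0))$, where $\phi$ increases from $0$ to $1$ on $[B-2,B-1]$. Letting $t\to\infty$ and then $t_0\to\infty$, we get
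\begin{equation}\label{outer}
\|u(t)\|_{H^1(x>Bt)}\to0.
\end{equation}

Let $a$ be smooth, zero on $(-\infty,v_0]$, constant on $[B+1,\infty)$, and such that $a'>0$ on $(v_0,B+1)$. Let $b(v)=\int_{v_0}^v\sigma a'$, and define
$$
G(t)=\int\big(a(x/t)e+b(x/t)\rho\big)\dd x,\qquad J(t)=\int a'(x/t)\,\mc J_{x/t}[u]\dd x,
$$
where $\mc J_v[u]=j_1+ve+\sigma(v)(j_0+v\rho)$. Then $G$ is bounded and
\begin{equation}\label{Gprime}
tG'=-J+O(t^{-2}),\qquad J\ge\int a'(x/t)u_{xx}^2\dd x-C.
\end{equation}
Fix $\eta>0$ so small that, wherever $|u|\le\eta$ and $v_0\le v\le B+1$,
\begin{equation}\label{coer}
\begin{gathered}
\mc J_v[u]\gtrsim u_{xx}^2+u_x^2+u^2,\\
j_0+v\rho\ge0,\qquad j_1+ve+\kappa(j_0+v\rho)\ge0.
\end{gathered}
\end{equation}

\begin{lemma}\label{good}
If $t_n\to\infty$ and $\vartheta(t_n)\to0$, then $\liminf J(t_n)\ge0$. If also $J(t_n)\to0$, then along a subsequence there are finitely many $c_i\in(v_0,B]$ and mutually diverging $x_{i,n}$, with $x_{i,n}/t_n\to c_i$, such that for each $w>v_0$
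\begin{equation}\label{goodres}
\Big\|u(t_n)-\sum_iQ_{c_i}(\cdot-x_{i,n})\Big\|_{H^1(x>wt_n)}\to0.
\end{equation}
\end{lemma}
\begin{proof}
We may assume that $J(t_n)$ is bounded. Use \eqref{prof} and pass to a subsequence with $x_{i,n}/t_n\to w_i\in[-\infty,\infty]$. By \eqref{Gprime}, $\int a'u_{xx}^2\dd x$ is bounded. So whenever $a'(w_i)>0$, the translates $r_n(\cdot+x_{i,n})$ tend to zero weakly in $H^2_{\loc}$ and strongly in $H^1_{\loc}$. All cross terms therefore vanish in the limit, and
$$
J(t_n)=\sum_{a'(w_i)>0}a'(w_i)\int\mc J_{w_i}[Q_i]\dd x+\int a'(x/t_n)\mc J_{x/t_n}[r_n]\dd x+o(1).
$$
By \eqref{solid}, a soliton $Q$ of speed $c$ satisfies
$$
\int\mc J_v[Q]\dd x=(v-c)\big(E(Q)+\sigma(v)M(Q)\big).
$$
For $v\ge v_0$ this is positive unless $c=v$. Indeed, for $c\ge\kappa$ we use $\sigma'>0$, and for $c<\kappa$ we use $E>-cM$ and $\sigma(v)>\kappa$. Both assertions now follow from \eqref{coer} and \eqref{outer}.
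\end{proof}

\begin{proof}[Proof of Theorem \ref{strong}]
Call a sequence $t_n\to\infty$ \emph{good} if $\vartheta(t_n)+|J(t_n)|\to0$. We pass to subsequences as needed. Since $a(v_0)=b(v_0)=0$, \eqref{goodres} implies
\begin{equation}\label{Glim}
G(t_n)\to\sum_i\Gamma(c_i,c_i),\qquad\Gamma(v,c):=a(v)E(Q_c)+b(v)M(Q_c).
\end{equation}
We have $\partial_v\Gamma=a'(v)M(Q_c)(\sigma(v)-\sigma(c))$. So $\Gamma(\cdot,c)$ has a strict minimum on $[v_0,B]$ at $v=c$.

\emph{Existence of good sequences.} Let $J_-$ be the negative part of $J$, and let $\tau_n\to\infty$. By \eqref{avg}, \eqref{Gprime} and Lemma \ref{good}, there are $K_n\to\infty$ such that $\tau_n/K_n\to\infty$ and
\begin{equation}\label{window}
\int_{\tau_n/K_n}^{K_n\tau_n}(\vartheta+J_-)\frac{dt}t\to0.
\end{equation}
On this interval $G$ is nonincreasing up to $o(1)$, and $\int|J|\dd t/t$ is bounded. So there are good sequences both in $[\tau_n/K_n,\tau_n]$ and in $[\tau_n,K_n\tau_n]$.

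In particular, there is a good sequence $t_n$ with $G(t_n)\to G_*:=\liminf_{t\to\infty}G(t)$. Fix it, together with the speeds $c_i$ of \eqref{goodres}. Let $m_t$ be the image of $\rho\dd x$ under $x\mapsto x/t$, restricted to $(v_0,\infty)$. Then $m_{t_n}\to m_*:=\sum_iM(Q_{c_i})\delta_{c_i}$ vaguely. By \eqref{mass}, $m_t$ is uniformly continuous as a function of $\log t$, for a metric that defines vague convergence.

\emph{Convergence of $m_t$.} Let $v_1<\ldots<v_p$ be the distinct values of the $c_i$. For $1\le l\le p$, let $\phi_l$ increase smoothly from $0$ to $1$ on a compact subinterval of $(v_{l-1},v_l)$, and set
$$
M_l(t)=\int\phi_l(x/t)\rho\dd x,\qquad E_l(t)=\int\phi_l(x/t)e\dd x.
$$
Let $\theta>0$ be small. We claim that for some $n$ we have $\dist(m_t,m_*)<\theta$ for all $t\ge t_n$. If not, let $\tau_n>t_n$ be the first time at which this distance equals $\theta$.

On $[t_n,\tau_n]$ there is little mass near the set where $\phi_l'(x/t)\ne0$, so $|u|\le\eta$ on this set. By \eqref{coer}, $M_l$ and $E_l+\kappa M_l$ are nonincreasing on $[t_n,\tau_n]$ up to $O(t_n^{-2})$. Since $\sigma>\kappa$ on $[v_0,\infty)$, the function
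$$
L(t)=\sum_{l=1}^p\big(a(v_l)-a(v_{l-1})\big)E_l(t)+\big(b(v_l)-b(v_{l-1})\big)M_l(t)
$$
is a combination of these quantities with positive coefficients. Also $L(t_n)\to G_*$.

Take any good sequence $t_n'\in[t_n,\tau_n]$, with speeds $c_i'$. For small $\theta$, none of them lies in any $\supp\phi_l'$. Let $l(i)$ be the number of indices $l$ with $\phi_l(c_i')=1$. Then
$$
G_*\ge\lim L(t_n')=\sum_i\Gamma(v_{l(i)},c_i')\ge\sum_i\Gamma(c_i',c_i')=\lim G(t_n')\ge G_*.
$$
So equality holds throughout. Hence $c_i'=v_{l(i)}$ and $M_l(t_n')-M_l(t_n)\to0$. We conclude that
\begin{equation}\label{same}
m_{t_n'}\to m_*,\qquad G(t_n')\to G_*.
\end{equation}

Now choose a good sequence $t_n'\in[\max(t_n,\tau_n/K_n),\tau_n]$; if $t_n\ge\tau_n/K_n$, take $t_n'=t_n$. By \eqref{Gprime}, \eqref{window}, \eqref{same} and the definition of $G_*$,
$$
\int_{t_n'}^{\tau_n}(\vartheta+|J|)\frac{dt}t\to0.
$$
So there is a good sequence $t_n''\in[t_n',\tau_n]$ with $t_n''/\tau_n\to1$. Applying \eqref{same} to it gives $m_{\tau_n}\to m_*$, a contradiction. Since $\theta$ can be arbitrarily small, $m_t\to m_*$ as $t\to\infty$.

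\emph{Conclusion.} All good sequences now have the same speeds, with the same multiplicities. By \eqref{Glim} and \eqref{window}, $G(t)\to G_*$, and therefore $\int_t^{2t}(\vartheta+|J|)\dd t'/t'\to0$. Thus $\vartheta+|J|\to0$ along a set of density one. Along this set, Lemma \ref{good} gives \eqref{resH1} and the assertions about the $x_j$, after we discard the solitons with $c_i<\beta$.

It remains to remove the exceptional set when the speeds are distinct. Let $\phi$ increase from $0$ to $1$ on a compact subinterval of $(v_0,B+1)$ that contains no $c_i$. As above, $\int\phi(x/t)\rho\dd x$ and $\int\phi(x/t)(e+\kappa\rho)\dd x$ are eventually nonincreasing, up to integrable errors. So they converge to their limits along good sequences. Taking differences of such weights and using \eqref{outer}, we see that $u(t)\to0$ in $H^1$ wherever $x/t$ stays away from $(-\infty,v_0]$ and from the $c_i$.

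Suppose that the speed $c_i$ is not repeated. Let $w(t)=\chi(x/t)u(t)$, where $\chi$ equals $1$ near $c_i$ and has small support. Then $M(w(t))\to M(Q_{c_i})$ and $E(w(t))\to E(Q_{c_i})$. Since $dM/dc>0$, Weinstein's coercivity estimate \cite{wein}, \cite{bss} applies:
$$
\inf_y\|w-Q_{c_i}(\cdot-y)\|_{H^1}^2\les|M(w)-M(Q_{c_i})|+|E(w)-E(Q_{c_i})|
$$
whenever the left side is sufficiently small. For $w=w(t)$, the left side is continuous in $t$ and tends to zero along $t_n$. Hence it tends to zero as $t\to\infty$.
\end{proof}

\section{Linear estimates}\label{linear}
In this section we prove Theorem \ref{lin}. We fix $U\in\mc N(f,A)$ and write $W=f(U)$. The Fourier transform is $\widehat g(\tau,\xi)=\iint e^{-i(\tau t+\xi x)}g\dd x\dd t$, and Sobolev spaces are those of $\R^2$.

\subsection{Notations and basic results}
The retarded and advanced fundamental solutions of $\partial_t+\partial_x^3$ are
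$$
\mc E_+(t,x)=\mathbf 1_{t>0}(3t)^{-1/3}\Ai\big(x/(3t)^{1/3}\big),\qquad\mc E_-(t,x)=-\mc E_+(-t,-x).
$$
The distribution $\mc E_\pm$ is smooth outside the half-line $\{t=0,\ \pm x\le0\}$.

\begin{lemma}\label{rep}
Let $\chi\in C_c^\infty(\R)$ equal $1$ on an open interval $I$. Then both distributions
$$
U+\mc E_\pm*\partial_x(\chi(t)W)
$$
are smooth on $I\times\R$, with local bounds depending only on $A$, $\chi$, $I$ and $\|W\|_\infty$. In particular, $U$ is smooth on $\{|t|<1/2,\ |x|>2A\}$.
\end{lemma}
\begin{proof}
Let $\Pi$ be a smooth Fourier multiplier in $x$, equal to $0$ for $|\xi|\le2A$ and to $1$ for $|\xi|\ge3A$. After applying $1-\Pi$, both distributions become band-limited $L^2$ solutions of the Airy equation on $I$. These are smooth.

By \eqref{duh}, applying $\Pi$ instead gives $-\Pi\mc E_\pm*\partial_x((1-\chi)W)$. Up to a constant, the kernel is
$$
\int e^{i\xi(x-x')+i\xi^3(t-t')}\xi\,\Pi(\xi)\dd\xi,
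$$
understood as the limit of smooth truncations in $\xi$. Let $(t,x)$ range over a compact subset of $I\times\R$, and let $t'\notin I$ and $|x'|\le A(1+|t'|)$. Outside a bounded set of $(\xi,t')$, the derivative of the phase has size $\gtrsim\xi^2\langle t'\rangle$. Integrating by parts, we find that the kernel and its derivatives decay rapidly in $t'$, uniformly in the truncation. This proves the first assertion.

For the second, take $I=(-1/2,1/2)$ and $\supp\chi\subset(-1,1)$. Use $\mc E_+$ for $x>2A$ and $\mc E_-$ for $x<-2A$.
\end{proof}

We estimate $\mc E_+$ with Kato's exponential weight \cite{kato}. The function $e^{x/2-t}\mc E_+$ is tempered. For compactly supported $g$, the Fourier transform of $e^{x/2-t}(\mc E_+*\partial_xg)$ is thus that of $e^{x/2-t}g$ multiplied by
$$
p(\tau,\xi)=\frac{i\xi-\frac12}{i(\tau-\xi^3+\frac34\xi)+\frac32\xi^2+\frac78},\qquad|p|\les\frac{\langle\xi\rangle}{|\tau-\xi^3|+\langle\xi\rangle^2}.
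$$
Let $\Omega=\{|\tau|\ge1,\ |\xi|\le2|\tau|^{1/3}\}$. Then
\begin{equation}\label{symbol}
|p|\les\frac{|\tau|^{-1/3}}{1+|\xi-\tau^{1/3}|}\ \text{ on }\Omega,\qquad|p|\les\langle\tau,\xi\rangle^{-2/3}\ \text{ off }\Omega.
\end{equation}
In particular, $g\mapsto\mc E_+*\partial_xg$ maps compactly supported $H^s$ functions to $H^{s+1/3}_{\loc}$.

\begin{proof}[Proof of Theorem \ref{lin}, part 1]
For $0\le s<m$, composition with $f\in C^{m-1,1}_{\loc}$ maps bounded sets of $H^s_{\loc}\cap L^\infty$ to bounded sets; see \cite[Section 5.3]{rs}. We start from $s=0$ and apply Lemma \ref{rep} repeatedly. This bounds $U$ in $H^s_{\loc}$ for every $s<m+1/3$, hence in $C^{m-1}_{\loc}$.
\end{proof}

\subsection{Oscillatory integrals along a level curve}
Now assume the hypotheses of part 2, and suppose for contradiction that $U_x$ vanishes somewhere on $\{t=0,\ U=h\}$.

Near such a point, the level set is a $C^9$ curve $t=T(x)$, with $T'=0$ at the point. If also $T''=0$, then $U_{xx}=0$, and \eqref{gkdv} gives $T'''=-U_{xxx}/U_t=1$. So these points are isolated. For small $\eta\in(0,1/2)$, the set $\{|t|<\eta,\ U=h\}$ is a curve on which $U_x$ vanishes only at finitely many points $(0,x_j)$. The order of tangency at $(0,x_j)$ is $n_j\in\{2,3\}$. Let $n=\max n_j$.

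For $a\in C_c^8(\{|t|<\eta\})$, consider the measure
$$
\sigma_a=a\,\partial_t\mathbf 1_{U>h}.
$$
It equals $\pm a\,|dx|$ on the level curve.

\begin{lemma}\label{oscint}
On $\Omega$ we have $|\widehat{\sigma_a}|\les|\tau|^{-1/3}$. If $a(0,x_j)\ne0$ for all $j$, then
$$
\int_1^\infty|\widehat{\sigma_a}(\tau,\tau^{1/3})|^2\dd\tau=\infty.
$$
\end{lemma}
\begin{proof}
Use a partition of unity. Away from the tangencies, the curve has the form $x=X(t)$. The phase $\tau t+\xi X(t)$ is then nonstationary on $\Omega$ for large $|\tau|$, and the contribution is $O(|\tau|^{-1})$.

Near $(0,x_j)$ the contribution is $\int e^{-i(\tau T(x)+\xi x)}b_j(x)\dd x$, where $b_j(x_j)=\pm a(0,x_j)$. By van der Corput's lemma it is $O(|\tau|^{-1/n_j})$, uniformly in $\xi$. This proves the first assertion.

Now take $\xi=\tau^{1/3}$ and substitute $x=x_j+\tau^{-1/n_j}y$. Apart from the constant $\xi x_j$, the phase converges to $T''(x_j)y^2/2$ if $n_j=2$, and to $y^3/6+y$ if $n_j=3$. For $|y|\ge Y\ge1$ and large $\tau$, its derivative is monotone on each side and has size $\gtrsim Y$. This region therefore contributes $O(1/Y)$ to the integral in $y$. So the contribution of $(0,x_j)$ is
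$$
\tau^{-1/n_j}e^{-i\tau^{1/3}x_j}\big(A_j+o(1)\big).
$$
Here $A_j/b_j(x_j)$ is a Fresnel integral if $n_j=2$, and equals $2^{4/3}\pi\Ai(2^{1/3})>0$ if $n_j=3$. Thus $A_j\ne0$.

The points $x_j$ are distinct, so the cross terms average to zero:
$$
\frac1L\int_L^{2L}\tau^{2/n}|\widehat{\sigma_a}(\tau,\tau^{1/3})|^2\dd\tau\to\sum_{n_j=n}|A_j|^2>0\qquad\text{as }L\to\infty.
$$
Since $2/n\le1$, the second assertion follows.
\end{proof}

\subsection{Radiation from a tangency}
\begin{proof}[Proof of Theorem \ref{lin}, part 2]
We first show that $U\in H^{m+1}_{\loc}$ near the line $t=0$.

Let $g=a\mathbf 1_{U>h}$, with $a$ as above. This function is bounded and has bounded variation, so $g\in H^{1/3}$. Moreover, $\partial_tg-\sigma_a\in L^2$. By \eqref{symbol} and Lemma \ref{oscint},
$$
\iint_\Omega|p\,\widehat{\sigma_a}|^2\dd\xi\dd\tau\les\int_{|\tau|\ge1}|\tau|^{-4/3}\dd\tau<\infty.
$$
Hence $\langle\tau,\xi\rangle p\,\widehat g\in L^2$, both on $\Omega$ and off $\Omega$. The weight $e^{x/2-t}$ can be absorbed into $a$, so
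\begin{equation}\label{gain}
\mc E_+*\partial_x(a\mathbf 1_{U>h})\in H^1_{\loc}.
\end{equation}

Suppose that $U\in H^{m+s}_{\loc}$ on a strip around $t=0$, where $0\le s\le1$. By part 1, this holds for $s=0$. For $|\alpha|=m$, the chain rule gives
\begin{equation}\label{chain}
\partial^\alpha W-\epsilon\,m!\,(\nabla U)^\alpha\mathbf 1_{U>h}\in H^s_{\loc}.
\end{equation}
Indeed, each remaining term is a locally Lipschitz function of $U$ times a product of derivatives of $U$. At most one of these derivatives has order greater than $m/2$, and it lies in $H^s_{\loc}$. The others are $C^1$.

Apply $\partial^\alpha$ in Lemma \ref{rep}, with $\chi$ supported in the strip. Terms in which $\chi$ is differentiated are smooth on $I\times\R$. By \eqref{gain} and \eqref{chain}, $U\in H^{m+\min(s+1/3,1)}_{\loc}$ on a thinner strip. After three steps we reach $s=1$.

Let $\chi(t)$ be supported in the last strip, with $\chi(0)=1$. Let $\phi(x)\in C_c^\infty$ equal $1$ for $|x|\le3A$. Then
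$$
(\partial_t+\partial_x^3)(\chi\phi\,\partial_t^mU)=-\partial_x(\chi\,\partial_t^mW)+\chi'\phi\,\partial_t^mU+\chi[\partial_x^3,\phi]\partial_t^mU.
$$
The second term on the right is in $H^1$. The third is smooth, by Lemma \ref{rep}. The Fourier transform of the left side vanishes on the curve $\tau=\xi^3$.

Differentiate this equation in $t$, and use \eqref{chain} with $s=1$. With $a=\epsilon\,m!\,\chi U_t^m$, we obtain
$$
\widehat{\sigma_a}(\tau,\tau^{1/3})=\widehat{g_1}(\tau,\tau^{1/3})+\tau^{-1/3}\widehat{g_2}(\tau,\tau^{1/3}),\qquad\tau\ge1,
$$
where $g_1,g_2\in L^2$ have compact support. By the Cauchy--Schwarz inequality in $x$ and Plancherel's theorem in $t$, $\sup_\xi|\widehat{g_i}(\tau,\xi)|\in L^2(d\tau)$. Hence the left side is in $L^2(1,\infty)$.

However, $U_t(0,x_j)\ne0$, so $a(0,x_j)\ne0$ for every $j$. This contradicts Lemma \ref{oscint}.
\end{proof}

\end{document}
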